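\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,tcolorbox,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\gcon}{G_{\mathtt{conn}}}
\newcommand{\gcov}{G_{\mathtt{cov}}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\lie}{\operatorname{lie}}
\newcommand{\cmc}{\textsc{Connected Max Coverage}}
\newcommand{\gst}{\textsc{Group Steiner Tree}}

\title{Tight Inapproximability of Connected Maximum Coverage\\ and Group Steiner Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \cmc{} we choose $k$ sets that induce a connected subgraph of a given graph and cover as many elements as possible. In \gst{} we seek a cheapest tree that meets each of $g$ groups in an $n$-vertex graph. We determine the order of the best approximation ratio for both problems. The two hypotheses we use concern formulas and polynomial equations, and are not contradicted by the recent refutation of ETH.

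\smallskip\noindent\textbf{FPT time.}
Unless constant-degree polynomial systems over $\F_2$ can be solved in randomized subexponential time, \cmc{} has no $o(\log k)$-approximation in time $f(k)\cdot n^{O(1)}$, even on trees. Ratio $O(\log k)$ is known in polynomial time, so parameterization does not improve the order of the ratio on general instances.

\smallskip\noindent\textbf{Polynomial time.}
Unless satisfiability of polynomial-size formulas can be decided in randomized time subexponential in the number of variables, \gst{} has no polynomial-time $o(\log^2(n+g))$-approximation, even on trees. Thus the ratio of Garg, Konjevod and Ravi is optimal, and polynomial time is strictly weaker than quasi-polynomial time for this problem. Under the same hypothesis, the logarithmic ratios for \cmc{} and submodular orienteering are optimal in polynomial time.

\smallskip\noindent
The main tool is a test, built from a covering code, by which a coverage objective holds a solution to choices that the tree does not record.
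\end{abstract}

\section{Introduction}

The greedy algorithm for \textsc{Max Coverage} attains a $1-1/e$ fraction of the optimum, and this is best possible unless $\mathsf P=\mathsf{NP}$~\cite{Feige}. Applications in networks and biology add the requirement that the chosen sets be connected in an auxiliary graph. This version has been studied in a series of papers on polynomial-time approximation~\cite{KPS,HR,DD,CGKUW}.

Inamdar, Jana, Kundu, Lokshtanov, Saurabh and Zehavi~\cite{IJKLSZ} began its study in FPT time. They gave approximation schemes for biclique-free set systems and proposed to classify the remaining cases. For general set systems, their lower bound on the coverage ratio is the constant inherited from \textsc{Max Coverage}. One might hope for a constant-factor FPT approximation in general, because the best $k$-vertex tree for an \emph{additive} objective can be found exactly in FPT time.

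\paragraph*{Group Steiner trees.}
The minimization counterpart is \gst. Garg, Konjevod and Ravi~\cite{GKR} gave an $O(\log n\log g)$-approximation on trees. General graphs have only just caught up~\cite{Roh,Almost,Tight}. In particular, Belgi and Nutov~\cite{BN}, building on work of Hajiaghayi and Yun, obtain ratio $O(\log^2 g)$ in polynomial time. They also obtain a logarithmic ratio for submodular orienteering, which yields ratio $O(\log k)$ for \cmc.

Halperin and Krauthgamer~\cite{HK} ruled out ratio $\log^{2-\varepsilon}g$ unless $\mathsf{NP}$ has quasi-polynomial Las Vegas algorithms. Grandoni, Laekhanukit and Li~\cite{GLL} raised the bound to $\Omega(\log^2g/\log\log g)$, assuming the Projection Games Conjecture and $\mathsf{NP}\not\subseteq\bigcap_{\varepsilon>0}\mathsf{ZPTIME}(2^{n^\varepsilon})$. The corresponding bound for submodular orienteering is $\Omega(\log n/\log\log n)$~\cite{CRSVZ}. These arguments also apply to quasi-polynomial time, where the $\log\log$ factor can in fact be saved~\cite{CEK,CP,GLL,GN}. So they cannot be pushed further. The natural linear program has gap $\Omega(\log^2g)$~\cite{HKKSW}, but to our knowledge the following questions were open.

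\begin{tcolorbox}[colback=blue!4!white,colframe=blue!60!black]
\begin{enumerate}[itemsep=0pt]
\item Does FPT time allow a constant ratio, or any ratio $o(\log k)$, for \cmc?
\item Can a polynomial-time algorithm beat the order of the Garg--Konjevod--Ravi ratio, even on trees?
\end{enumerate}
\end{tcolorbox}

\noindent We answer both in the negative, under the hypotheses below.

\subsection{The Problems and the Hypotheses}

We use the two-graph formulation of~\cite{IJKLSZ}, where the problem is called \textsc{PartialConRBDS}.

\begin{tcolorbox}[title=\cmc,colback=white]
\textbf{Input:} A graph $\gcon$ on a set $R$ of red vertices, a bipartite graph $\gcov$ between $R$ and a set $B$ of blue vertices, and integers $k,t$.

\textbf{Question:} Is there a set of at most $k$ red vertices that is connected in $\gcon$ and has at least $t$ neighbors in $\gcov$?
\end{tcolorbox}

For $\alpha\ge1\ge\beta>0$, an \emph{$(\alpha,\beta)$-approximation} returns on every yes-instance a connected set of at most $\alpha k$ red vertices with at least $\beta t$ neighbors. An instance of \gst{} is an undirected $n$-vertex graph with edge costs, a root, and $g$ vertex sets called groups. The goal is a cheapest tree that contains the root and meets every group.

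The Exponential Time Hypothesis was refuted in October 2026; see~\cite{SH}. We use two analogues for richer constraints. Algorithms may be randomized with bounded error throughout.

\begin{description}
\item[Formula-ETH.] There are constants $d,\delta>0$ such that satisfiability of Boolean formulas with $N$ variables and size at most $N^d$ cannot be decided in time $O(2^{\delta N})$.
\item[Poly-ETH.] There are constants $d,\delta>0$ such that solvability of systems of polynomially many equations of degree at most $d$ in $N$ variables over $\F_2$ cannot be decided in time $O(2^{\delta N})$.
\end{description}

Formula-ETH follows from Poly-ETH. It also follows from the randomized form of the polynomial-clause CNF-ETH used in~\cite{BN2}. We know of no subexponential algorithm even for quadratic systems; see~\cite{Dinur} for exponential ones. Both hypotheses are stronger than that of~\cite{HK}. A strengthening is to be expected: by the quasi-polynomial algorithms above, a quasi-polynomial reduction from SAT with our gap would put $\mathsf{NP}$ in quasi-polynomial time.

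\subsection{Our Results}

\begin{theorem}\label{thm:fpt}
Assume Poly-ETH and let $\alpha(k)/\beta(k)=o(\log k)$. For no function $f$ does \cmc{} have an $(\alpha(k),\beta(k))$-approximation running in time $f(k)\cdot|\mathcal I|^{O(1)}$ on instances $\mathcal I$. This holds even when $\gcon$ is a tree.
\end{theorem}

\begin{theorem}\label{thm:poly}
Assume Formula-ETH and let $\alpha(k)/\beta(k)=o(\log k)$. Then \cmc{} has no polynomial-time $(\alpha(k),\beta(k))$-approximation. This holds even when $\gcon$ is a tree and every red vertex has at most one blue neighbor.
\end{theorem}

Both bounds are tight. An optimal solution lies on a closed walk with at most $2k-2$ edges. After guessing a vertex of it, the algorithm of~\cite[Theorem~3(i)]{BN} finds such a walk that covers an $\Omega(1/\log k)$ fraction of the optimum. Each half of the walk has at most $k$ vertices, so the better half is a $(1,\Omega(1/\log k))$-approximation.

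\begin{theorem}\label{thm:gst}
Assume Formula-ETH. Then \gst{} has no polynomial-time approximation with ratio $o(\log^2(n+g))$, even on trees.
\end{theorem}

This matches the ratios $O(\log n\log g)$ of~\cite{GKR} and $O(\log^2g)$ of~\cite{BN}. It also shows that the quasi-polynomial ratio $O(\log^2g/\log\log g)$ is unattainable in polynomial time.

\paragraph*{A hard tree with logarithmically many levels.}
All three theorems come from one construction. Fix $d$. A \emph{source instance} $\varphi$ with $N$ variables is either a formula of size at most $N^d$ or a system of at most $2N$ equations of degree at most $d$ over $\F_2$. A subtree is \emph{rooted} if it contains the root.

\begin{theorem}[Tree Theorem]\label{thm:tree}
There is an absolute integer constant $C_0$ such that for every $d$ and every power of two $T\ge2$ there are constants $C_T,H_T\ge1$ with the following property. Let $\varphi$ be a source instance and $H$ a power of two with $H_T\le H\le N/T$. If $\varphi$ is a formula, assume also $H>N/(2T)$. Put $\Gamma=C_T/H$.

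In time $2^{C_0N\log T/T}$ we can construct a rooted tree $\cT$ with nonnegative node costs $c$, and draw a sample from a distribution on sets $X$ of its leaves, such that:
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item If $\varphi$ is satisfiable, some rooted subtree with at most $2^{C_0H\log T}$ nodes and cost at most $\Gamma$ meets every possible $X$.
\item If $\varphi$ is unsatisfiable, every rooted subtree $S$ satisfies $\Pr[S\cap X\ne\emptyset]\le c(S)$.
\item Every path that starts at the root has cost at most $\Gamma$.
\end{enumerate}
\end{theorem}

The constant $T$ is chosen to defeat the exponent in the running time of a given algorithm. The gap $1/\Gamma$ is then linear in $H$. We take $H$ constant for Theorem~\ref{thm:fpt}, and $H\approx N/T$ for the other two.

\paragraph*{Earlier ideas that we use.}
Trees with a test and a share of the cost at every level come from~\cite{HK}. Our agreement test and the top layer in Section~\ref{sec:gst} are versions of the partition test of Lund and Yannakakis~\cite{LY}. Our accounting is in the spirit of second-moment estimates for percolation on trees~\cite{Lyons,HKKSW}. Step~1 combines standard tools: sum-check arguments~\cite{LFKN,GoldKR}, the column test of Ligero~\cite{Ligero}, and vector-valued symbols as in~\cite{GLRSW}.

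The closest recent work is on the hardness of directed and node-weighted Steiner problems; see~\cite{BN2} and the concurrent papers listed there. In those reductions a path chooses an assignment block by block, paths merge so that the choices are forgotten, and a later wrong answer reaches few terminals. We follow this plan, but paths in a tree cannot merge. The comparison test and its dyadic arrangement, which replace merging, are the new ingredients.

\subsection{Consequences for the Dichotomy Program}

The program of~\cite{IJKLSZ} restricts $\gcon$ to a class $\mathcal C$ and $\gcov$ to a class $\mathcal D$. Under Poly-ETH we now have the following picture.

\begin{description}[itemsep=0pt]
\item[$\mathcal C$ = bounded degree, $\mathcal D$ = arbitrary.] The problem is solvable exactly in FPT time~\cite{IJKLSZ}.
\item[$\mathcal C$ = stars or cliques, $\mathcal D$ = arbitrary.] The greedy algorithm attains $1-1/e$.
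\item[$\mathcal C\supseteq$ trees, $\mathcal D$ = biclique-free.] There is an FPT approximation scheme~\cite{IJKLSZ}. In polynomial time the best ratio is $\Theta(\log k)$, by Theorem~\ref{thm:poly}.
\item[$\mathcal C\supseteq$ trees, $\mathcal D$ = arbitrary.] The best ratio is $\Theta(\log k)$ in both FPT and polynomial time, by Theorem~\ref{thm:fpt}.
\end{description}

\section{Technical Overview}

The tree $\cT$ consists of the transcripts of a protocol between a verifier and a prover. The intended solution buys every challenge and one answer to each. A random element walks down the tree, possibly splitting or dying, and $X$ is the set of accepting leaves that it reaches.

\begin{description}
\item[1. Where the $\log\log$ factor is lost.]
In~\cite{HK} each level holds a whole hard instance. This forces large degrees and leaves room for only $\log n/\log\log n$ levels. We want $H$ levels with a constant number of challenges each. So we spread one encoded assignment, a \emph{table} of $HT$ symbols, over all levels, with $T$ symbols per level. A path cannot record the table, since then $\cT$ would have $2^N$ nodes. It records only $O(1)$ symbols per level.

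\item[2. Defining the table.]
Each level asks for a few of its $T$ symbols. An \emph{agreement test} penalizes solutions that give different values for the same symbol in sibling branches. Plurality values then define a table along each path. At the end, the verifier checks the table by reading some more symbols. If $\varphi$ is unsatisfiable, the prover must lie about a constant fraction of these. The difficulty is to penalize a lie told long after the symbol was defined.

\item[3. Comparing two rounds.]
Suppose that an early and a late round both ask for random symbols. The element picks $K$ addresses and hashes their values to a string in $\{0,1\}^K$. It tries every way of asking for $\rho$ of them late and the others early, where $\rho$ is slightly below $K/2$. A branch can survive only if flipping the late bits of the claimed string gives a word of a fixed code. Every string is at distance exactly $\rho$ from some codeword, so a truthful prover always survives.

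Each false late bit in a surviving branch brings the \emph{true} string one step closer to that codeword, and each false early bit moves it one step away. Very few strings are much closer than $\rho$ to the code. Hence the branches that lie noticeably more in the late round mostly survive inside one rare event, which is the same for all of them. Buying many such branches covers little.

\item[4. All scales at once.]
We ask for $\operatorname{poly}(s)$ random symbols at the end of every dyadic interval of $2^s$ levels, and compare each such round with that of the parent interval. The total length stays $O(H)$, and the tolerated increases in the lie rate have a small sum. A cheating prover must therefore fail tests of constant total weight. Its coverage shrinks by a constant factor, up to an additive $O(1/H)$.

\item[5. Repetition.]
We run the protocol in $O(\log H)$ phases, so that only the additive terms remain. Phase $i$ has about $H/i^2$ levels with $Ti^2$ symbols each. The total length is still $O(H)$. The additive terms grow polynomially in $i$ and are damped geometrically.
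\end{description}

\section{Preliminaries}

Logarithms are binary and $[n]=\{1,\dots,n\}$. For brevity our algorithms draw exactly uniform samples from finite sets. Simulating this with coin flips adds a negligible error.

A \emph{protocol} is a fixed sequence of rounds. In each round the verifier sends a \emph{challenge}, uniform in a finite set that depends only on the round, and the prover returns an \emph{answer}. Acceptance is a function of the transcript. The \emph{transcript tree} has a node for each sequence of completed rounds. If $v$ is a descendant of $u$, let $p(u,v)$ be the probability of the challenges recorded between $u$ and $v$. Write $p(v)$ when $u$ is the root. A \emph{strategy} is a rooted subtree that contains, at each of its internal nodes, exactly one child per challenge. The values $p(v)$ at each depth of a strategy sum to $1$.

We use three standard results.

\begin{proposition}[Gilbert--Varshamov]\label{prop:code}
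For every $j$, a binary linear code of dimension $j$, length $8j$ and relative distance at least $1/4$ can be constructed in time $2^{O(j)}$.
\end{proposition}

Applied coordinatewise, such a code maps $V^j$ to $V^{8j}$ with the same relative distance, for every vector space $V$ over $\F_2$. If $V$ is a vector space over an extension field $\F$, the map is $\F$-linear.

Index the variables of a formula by distinct points of a Boolean cube of dimension $O(\log N)$. For an assignment $w$, let $\widehat w$ be its multilinear extension, with value $0$ at unused points.

\begin{proposition}[{\cite{GoldKR}; see~\cite[Section~4.6]{Thaler}}]\label{prop:gkr}
For a formula $\varphi$ of size $N^{O(1)}$ and a finite field $\F$, there is a protocol with $O(\log^2N)$ rounds of $O(1)$ field elements each. Its polynomial-time verifier either rejects or outputs a point $x$ and a value $y$. If $w$ satisfies $\varphi$, some strategy always produces an output with $\widehat w(x)=y$. If $w$ does not, every strategy produces such an output with probability $O(\log^2N)/|\F|$.
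\end{proposition}

This is the protocol of Goldwasser, Kalai and Rothblum, applied after balancing $\varphi$ to depth $O(\log N)$ and stopped just before its single access to the input.

\begin{proposition}[\cite{ALMSS,Raz}]\label{prop:lc}
Given a formula of size $N^{O(1)}$ and $0<\eta<1/2$, one can construct in time $N^{O(\log(1/\eta))}$ a bipartite multigraph, two label sets, and a map $\psi_{e}$ from left labels to right labels for each edge $e$. A labeling satisfies $e$ if $\psi_e$ maps the label of its left end to that of its right end. If the formula is satisfiable, some labeling satisfies all edges. Otherwise every labeling satisfies at most an $\eta$ fraction.
\end{proposition}

\section{Proof of the Tree Theorem}

Fix $\varphi,T,H$ as in Theorem~\ref{thm:tree}. We assume throughout that $H$ is sufficiently large in terms of $T$ and $d$. Put
\[
\ell=\log H,\qquad b=\lceil 64N/(HT)\rceil,\qquad \Sigma=\F_2^b .
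\]
Then $Hb\le65N/T$. Let $A$ be a set of $HT$ \emph{addresses}. A \emph{table} is a map $\tau:A\to\Sigma$.

In an \emph{opening round}, the challenge is a sequence of independent, identically distributed subsets of $A$, called \emph{queries}. The answer assigns a symbol to each address in their union. Suppose that $A'\subseteq A$ meets every query. The \emph{lie rate} of the round on $A'$, relative to $\tau$, is the average over its queries $Q$ of the fraction of addresses in $Q\cap A'$ at which the answer differs from $\tau$.

\subsection{Step 1: A Protocol That Forces Many Lies}

\begin{lemma}\label{lem:outer}
There are a partition of $A$ into \emph{columns} of equal size and a \emph{checking protocol} with $r\le\ell^3$ rounds as follows. Its last round is an opening round whose queries are $\ell^{10}$ uniformly random columns. Moreover:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
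\item The challenges have $\ell^{O(1)}$ bits and the answers at most $Hb/\ell^2$ bits in total. Acceptance can be decided in time $2^{O(H)}N^{O(1)}$.
\item If $\varphi$ is satisfiable, there are a table $\tau$ and a strategy that answers the last round according to $\tau$ and is always accepted.
\item If $\varphi$ is unsatisfiable, then for every table and every strategy, the probability of acceptance with lie rate below $2^{-7}$ on $A$ in the last round is less than $H^{-2r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\F$ be the field with $2^{\ell^{14}}$ elements. Let $M$ and $m$ be the least powers of two that are at least $\ell^{13}$ and $\ell^{17}$, respectively. Then $L=HT/(64mM)$ is an integer.

\emph{Encoding.} We have $mMLb\ge N$. After adding dummy variables, write an assignment as $w=(w_1,\dots,w_m)$ with $w_i\in(\Sigma^L)^M$. Let $E:(\Sigma^L)^M\to(\Sigma^L)^{8M}$ be the code of Proposition~\ref{prop:code}, and form the array with rows $E(w_1),\dots,E(w_m)$. Each of its $8M$ columns lies in $\Sigma^{mL}$. Encode each column into $\Sigma^{8mL}$ by an \emph{inner} code from the same proposition. This gives $64mML=HT$ symbols, which form the table of $w$ and define the columns of $A$.

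Extend $E$ linearly over $\F$. A \emph{claim} is a pair $(\lambda,y)\in\F^m\times\F^{MLb}$. It is \emph{true for $w$} if $\sum_i\lambda_iw_i=y$. The vector $y$ has at most $THb/\ell^3$ bits.

\emph{Reduction to claims.} The first part of the protocol either rejects or outputs $O(1)$ claims. If $w$ satisfies $\varphi$, some strategy always makes it output claims true for $w$. For a fixed $w$ that does not, this will happen with probability at most $\ell^{O(1)}/|\F|$.

For a formula we have $\log N=O(\ell)$. Index each variable by its block $i\in[m]$ and its position in the block, and run Proposition~\ref{prop:gkr}. Split the output point accordingly as $(x',x'')$. Then $\widehat w(x',x'')=\widehat y(x'')$ for $y=\sum_i\lambda_iw_i$, where $\lambda_i$ is the $i$-th multilinear Lagrange polynomial evaluated at $x'$. The prover sends $y$. The verifier checks $\widehat y(x'')$ against the output value and outputs the claim $(\lambda,y)$.

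For a system of equations, split the polynomials into $m^{d+1}$ lists of equal length, padding with zeros. The verifier sends uniform coefficients from $\F$, one per list. Let $P$ be the resulting linear combination of the lists, a vector of $\lceil2N/m^{d+1}\rceil$ polynomials. If $w$ is not a solution, then $P(w)\ne0$ except with probability $1/|\F|$. Each monomial involves at most $d$ blocks, so
\[
P(w)=\sum_{\iota\in[m]^d}P_\iota(w_{\iota_1},\dots,w_{\iota_d})
\]
for polynomial maps $P_\iota$ of degree at most $d$. Identify $[m]^d$ with a subset of $\F$ and let $\mathcal L_\iota$ be its Lagrange polynomials. Define
\[
W_j(x)=\sum_\iota \mathcal L_\iota(x)w_{\iota_j},\qquad
\Psi(x)=\sum_\iota \mathcal L_\iota(x)P_\iota(W_1(x),\dots,W_d(x)).
\]
Then $\deg\Psi<(d+1)m^d$ and $\sum_\iota\Psi(\iota)=P(w)$. The prover sends a polynomial $\widetilde\Psi$ with the same degree bound, which takes $O(N/\ell^3)$ bits. The verifier checks $\sum_\iota\widetilde\Psi(\iota)=0$ and sends a uniform $x\in\F$. The prover sends $y_1,\dots,y_d$. The verifier checks $\widetilde\Psi(x)=\sum_\iota \mathcal L_\iota(x)P_\iota(y_1,\dots,y_d)$ and outputs the claims $W_j(x)=y_j$. If $P(w)\ne0$ and the first check passes, then $\widetilde\Psi\ne\Psi$. The second check can then pass with all claims true only if $x$ is a root of $\widetilde\Psi-\Psi$. This gives the required error bound.

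\emph{Testing the claims.} The verifier sends a uniform $\lambda\in\F^m$ and the prover completes it to one more claim. The opening round follows. The verifier checks that every opened column $j$ is an inner codeword. It also checks that the message $(a_1,\dots,a_m)$ of this codeword satisfies $\sum_i\lambda_ia_i=E(y)_j$ for every claim $(\lambda,y)$.

The last answer has at most $\ell^{10}HTb/(8M)$ bits. All answers together have $O(THb/\ell^3)$ bits, which is at most $Hb/\ell^2$. Items (i) and (ii) follow.

\emph{Soundness.} Fix a table and decode each column to a nearest inner codeword. This gives an $m\times8M$ array $U$. Call column $j$ \emph{violated} if $\sum_i\lambda_iU_{ij}\ne E(y)_j$ for some claim $(\lambda,y)$.

Suppose first that on some set of at least $7/8$ of the columns, every row $U_i$ agrees with a codeword $E(w_i)$. The assignment $w$ does not satisfy $\varphi$. So, except with probability $\ell^{O(1)}/|\F|$, the verifier rejects or some claim is false for $w$. In the latter case at least $1/4-1/8=1/8$ of the columns are violated.

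Suppose instead that there is no such set. On each set of at least $7/8$ of the columns, some row agrees with no codeword. This remains true over $\F$, as one sees by applying an $\F_2$-linear map $\F\to\F_2$ that fixes $1$. So the vectors $\lambda$ for which $\sum_i\lambda_iU_i$ agrees with a codeword on that set form a proper subspace. By a union bound, except with probability $2^{8M}/|\F|$, the last claim makes at least $1/8$ of the columns violated.

If $1/8$ of the columns are violated, then at least $1/16$ of the queries are, except with probability $e^{-\ell^{10}/64}$. To be accepted, the prover must answer each of these with an inner codeword other than the decoded one. Such an answer differs from the table on at least $1/8$ of the column. The lie rate is then at least $2^{-7}$. The exceptional probabilities sum to less than $2^{-2\ell^4}\le H^{-2r}$.
\end{proof}

\subsection{Step 2: Construction of the Tree}

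We fix the absolute constants
\[
\kappa=2^{-17},\qquad q_s=2^9(s+1)^2,\qquad \rho_s=2q_s^4,\qquad K_s=4q_s^4+q_s^3\qquad(s\ge0).
\]
Note that $\sum_s1/q_s<2^{-8}$.

The full protocol has $i^\star=\lceil\kappa^{-1}\ln H\rceil$ consecutive \emph{phases}. Let $\nu_i$ be the least power of two that is at least $i^2$. Phase $i$ has parameters $h=H/\nu_i=2^D$ and $T'=T\nu_i$. In this phase we identify $A$ with $[h]\times[T']$ in an arbitrary way.

Consider the dyadic intervals $I\subseteq[h]$. If $|I|=2^s$, we say that $I$ has \emph{scale} $s$. Put $A_I=I\times[T']$. The phase has an opening round for each $I$, called \emph{round $I$}. These rounds are ordered by right endpoint, and then by increasing length. Round $I$ has $K_s$ queries.
\begin{itemize}[itemsep=0pt]
\item If $s=0$, a query is one uniform address of $A_I$.
\item If $I$ has halves $I'$ and $I''$, a query consists of independent uniform addresses of $A_{I'}$ and $A_{I''}$.
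\end{itemize}
After round $[h]$, the phase runs the checking protocol.

Let $\cT$ be the transcript tree of the full protocol. A leaf is \emph{accepting} if the checking protocol accepts in every phase. The verifier ignores the answers in the rounds $I$; they matter only to the random set $X$.

The \emph{successor} $I^+$ of round $I$ is the round of the parent interval. The successor of $[h]$ is the last round of the phase. Since $K_D=O(\ell^8)$, the rounds $I$ and $I^+$ both have the following property.

\begin{quote}
(U) There are at least $K_s$ queries. Every query meets $A_I$ in the same positive number of addresses, and all addresses of $A_I$ are equally likely to lie in a query.
\end{quote}

\subsection{Step 3: Construction of the Random Set}

\begin{lemma}\label{lem:cover}
Let $q=q_s$, $\rho=\rho_s$ and $K=K_s$. In time $2^{O(K)}$ one can construct $C_s\subseteq\{0,1\}^K$ such that:
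\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item every string is at Hamming distance exactly $\rho$ from some word of $C_s$;
\item at most a $2^{-q}$ fraction of all strings are within distance $\rho-q^3/4$ of $C_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V=\binom K\rho2^{-K}$. By averaging, some sphere of radius $\rho$ contains at least a $V$ fraction of any given set. So the greedy algorithm achieves (i) with at most $2K/V$ words. For $1\le j\le\rho$,
\[
\binom K{j-1}\Big/\binom Kj\le\frac\rho{K-\rho}=\frac{2q}{2q+1}\le e^{-1/(3q)}.
\]
A ball of radius $\rho-q^3/4$ therefore has measure at most $KVe^{-q^2/12}$. The fraction in (ii) is at most $2K^2e^{-q^2/12}\le2^{-q}$.
\end{proof}

For each $y\in\{0,1\}^K$, fix a word of $C_s$ at distance $\rho$ from $y$. Let $J(y)\subseteq[K]$ be the set of $\rho$ positions at which they differ.

A \emph{move} at a node $u$ randomly selects some descendants of $u$, all at one depth. There are three kinds.

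\paragraph*{Plain move.} Draw a challenge for the next round and select all children with that challenge.

\paragraph*{Agreement test.} This is available when the next round is a round $I$ of scale $0$. Draw two independent challenges $\chi_0,\chi_1$. Let $O$ be the set of addresses that occur in both, and draw a uniformly random function $f:\Sigma^O\to\{0,1\}$. For $j=0,1$, select the children with challenge $\chi_j$ whose answer restricted to $O$ has $f$-value $j$.

\paragraph*{Comparison test.} This is available when the next round is any round $I$. It spans all rounds from $I$ to $I^+$ inclusive. Let $K=K_s$ and $\rho=\rho_s$, where $s$ is the scale of $I$.

\begin{tcolorbox}[colback=green!4!white,colframe=blue!60!black,title=The comparison test for $I$]
\begin{enumerate}[itemsep=0pt,leftmargin=*]
\item Draw a default challenge for each round that the test spans.
\item Draw independent uniform addresses $x_1,\dots,x_K\in A_I$ and uniformly random functions $f_1,\dots,f_K:\Sigma\to\{0,1\}$.
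\item For each $j$, draw an \emph{early query} as in round $I$ and a \emph{late query} as in round $I^+$, each conditioned on containing $x_j$.
\item Draw uniform injections $e$ and $e^+$ from $[K]$ to the query positions of rounds $I$ and $I^+$, respectively.
\end{enumerate}
For $J\subseteq[K]$ with $|J|=\rho$, obtain a challenge sequence $\chi_J$ from the defaults as follows. For $j\notin J$, put the early query of $j$ at position $e(j)$ of round $I$. For $j\in J$, put the late query of $j$ at position $e^+(j)$ of round $I^+$.

\smallskip
Let $v$ be a descendant of $u$ at the end of round $I^+$ with challenges $\chi_J$. Let $y_j$ be the $f_j$-value of its answer at $x_j$, taken from round $I$ if $j\notin J$ and from round $I^+$ if $j\in J$. We say that $v$ is \emph{selected through $J$} if $J(y)=J$. The move selects all nodes that are selected through some $J$.
\end{tcolorbox}

Before a round $I$ of scale $s$, we choose the comparison test with probability
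\[
\pi_s=\tfrac1{16}\bigl(2^{-s}+2^{s-D}\bigr).
\]
If $s=0$, we choose the agreement test with probability $1/2$. In all remaining cases, including the rounds of the checking protocol, we choose the plain move. Note that $\sum_{s=0}^D\pi_s<1/4$.

Now define a random set $X(u)$ for each node $u$. For a leaf, $X(u)=\{u\}$ if $u$ is accepting and $X(u)=\emptyset$ otherwise. At any other node, choose and perform a move. Let $X(u)$ be the union of independent samples $X(v)$ over the selected nodes $v$. Finally, let $X$ be the set of the root.

\begin{lemma}\label{lem:complete}
If $\varphi$ is satisfiable, some strategy meets every possible $X$.
\end{lemma}

\begin{proof}
Take the table $\tau$ and the strategy of Lemma~\ref{lem:outer}(ii). Use that strategy in every phase and answer all rounds $I$ according to $\tau$. All resulting leaves are accepting. It suffices to show that every move at a node of this strategy selects another of its nodes.

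This is clear for plain moves. The agreement test selects the truthful child with challenge $\chi_j$, where $j=f(\tau|_O)$. In the comparison test, truthful answers give $y=(f_j(\tau(x_j)))_j$ whatever $J$ is. So the truthful node with challenges $\chi_{J(y)}$ is selected.
\end{proof}

\subsection{Step 4: What a Single Move Loses}

In Steps 4 and 5, $\varphi$ is unsatisfiable and $S$ is an arbitrary rooted subtree. It may omit challenges and may contain many answers to the same challenge. Define the potential
\[
z(u)=1-\sqrt{\Pr[X(u)\cap S=\emptyset]}\ \in[0,1].
\]
Then $z(u)=0$ for $u\notin S$, and $\Pr[X(u)\cap S\ne\emptyset]\le2z(u)$.

For a move $\mu$ at $u$, put
\[
Z=1-\prod_{v\text{ selected}}(1-z(v)),\qquad z_\mu(u)=1-\sqrt{\E(1-Z)^2}.
\]
Here $\E(1-Z)^2$ is the probability that $X(u)$ misses $S$, given that $\mu$ is chosen. Let $\pi_\mu$ be the probability of choosing $\mu$. Concavity of the square root gives
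\begin{equation}\label{eq:mix}
z(u)\le\sum_\mu\pi_\mu z_\mu(u).
\end{equation}
We also have
\begin{equation}\label{eq:var}
Z\le\sum_{v\text{ selected}}z(v),\qquad z_\mu(u)\le\E Z-\tfrac12\Var Z .
\end{equation}
For the second inequality, note that $\sqrt{\E(1-Z)^2}$ and $\E(1-Z)$ lie in $[0,1]$ and that their squares differ by $\Var Z$. The agreement test exploits slack in the first inequality, and the comparison test exploits the variance.

Give a test $\mu$ for the interval $I$ the \emph{weight} $\omega_\mu=|I|/h$ and the \emph{strength} $a_\mu=\omega_\mu/(32\pi_\mu)$. Agreement tests have strength $1/(16h)$. Comparison tests of scale $s$ satisfy
\begin{equation}\label{eq:strength}
a_\mu\le\min\{1/2,\ 4^s/(2h)\}.
\end{equation}

\paragraph*{Decoding.}
Let $u$ be a node just before a round $I$ of scale $0$. For $x\in A_I$ and $\sigma\in\Sigma$, the \emph{mass} of $\sigma$ at $x$ is the sum of $p(u,v)z(v)$ over the children $v$ that answer $\sigma$ at $x$. Let $\tau(x)$ be a symbol of largest mass, with ties broken in a fixed way. We keep this value at all descendants of $u$ in the same phase.

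Thus, for every interval $I$, a node just before round $I$ determines $\tau$ on $A_I$. A node just before the checking protocol determines the whole table. Let $\lie(I)$ and $\lie^+(I)$ be the lie rates on $A_I$, relative to $\tau$, of rounds $I$ and $I^+$. A transcript \emph{fails}
\begin{itemize}[itemsep=0pt]
\item the agreement test for $I$ if $\lie(I)>0$;
\item the comparison test for $I$ of scale $s$ if $\lie^+(I)\ge\lie(I)+1/q_s$.
\end{itemize}
Failure is a property of the transcript, whether or not the test is performed. In the next two lemmas, $v$ ranges over the descendants of $u$ at the end of the test, and $\mathrm{fail}(v)\in\{0,1\}$ indicates failure.

\begin{lemma}\label{lem:agree}
For an agreement test $\mu$ at $u$ with strength $a$,
\[
z_\mu(u)\le\sum_vp(u,v)\Bigl(1-\frac a2\,\mathrm{fail}(v)\Bigr)z(v)+\frac{(T')^{2K_0+2}}{h^2}.
\]
\end{lemma}

\begin{proof}
Write $p=p(u,v)=(T')^{-K_0}$ and $W=\sum_vp\,z(v)$. If $W\ge2$, the right side is at least $1$ and we are done. So assume $W<2$. Each child is selected with probability at most $p/2+p/2=p$.

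Choose $x\in A_I$ so that the total mass $Y$ of the symbols other than $\tau(x)$ at $x$ is largest. A failing child is wrong at some address, so
\[
\sum_vp\,\mathrm{fail}(v)z(v)\le T'Y .
\]
If $Y=0$, the lemma follows from \eqref{eq:var}. Otherwise split $\Sigma$ into two classes of mass at least $Y/2$ each at $x$. To do so, add symbols to the first class until it has mass at least $Y/2$. The excess is at most the mass of $\tau(x)$, so at least $Y/2$ remains.

By averaging over challenges, for $j=0,1$ there are a challenge $\chi_j$ and a set $V_j$ of children with that challenge, such that their answers at $x$ lie in class $j$ and $\sum_{v\in V_j}z(v)\ge Y/2$. With probability $p^2$ the test draws exactly $(\chi_0,\chi_1)$. Condition on this event.

Let $Z_j=1-\prod(1-z(v))$, where the product is over the nodes of $V_j$ with $f$-value $j$. All these nodes are selected. Since $x\in O$, the variables $Z_0$ and $Z_1$ depend on disjoint sets of inputs to $f$, so they are independent. The values of $Z_j$ under $f$ and under $1-f$ sum to at least
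\[
1-\prod_{v\in V_j}(1-z(v))\ge1-e^{-Y/2}\ge Y/4,
\]
where we used $Y\le W<2$. Hence $\E Z_j\ge Y/8$. Combining $Z_0$ and $Z_1$ exactly and applying the union bound to everything else gives
\[
Z\le\sum_{v\text{ selected}}z(v)-Z_0Z_1 .
\]
Removing the conditioning, we get $z_\mu(u)\le\E Z\le W-p^2Y^2/64$. Finally,
\[
\frac a2T'Y\le\frac{p^2Y^2}{64}+\frac{4a^2(T')^2}{p^2},
\]
and the last term is at most $(T')^{2K_0+2}/h^2$.
\end{proof}

\begin{lemma}\label{lem:compare}
For a comparison test $\mu$ of scale $s$ at $u$ with strength $a$,
\[
z_\mu(u)\le\sum_vp(u,v)\Bigl(1-\frac a2\,\mathrm{fail}(v)+a2^{-q_s}\Bigr)z(v)+a^22^{-q_s}.
\]
\end{lemma}

\begin{proof}
Drop the subscript $s$ from $q_s,\rho_s,K_s$. The node $u$ determines $\tau$ on $A_I$. Hence the string $\xi=(f_j(\tau(x_j)))_{j\in[K]}$ is uniform and does not depend on $v$. Let $\cE$ be the event that $\xi$ is within distance $\rho-q^3/4$ of $C_s$. By Lemma~\ref{lem:cover}, $\Pr[\cE]\le2^{-q}$. We claim that
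\begin{align}
\Pr[v\text{ is selected}]&\le p(u,v)&&\text{for all }v,\label{eq:critical}\\
\Pr[v\text{ is selected and not }\cE]&\le p(u,v)/2&&\text{for failing }v.\label{eq:leak}
\end{align}

Fix $v$ and $J$. By (U), drawing $x_j$ and then a query containing it is the same as drawing an unconditioned query $Q$ and then a uniform $x_j\in Q\cap A_I$. Each $x_j$ is used for one query of $\chi_J$. So, for all fixed $e$ and $e^+$, the sequence $\chi_J$ equals the challenges of $v$ with probability $p(u,v)$.

Condition on this equality. The injections remain uniform and independent. Given the injections, the addresses $x_j$ are independent, and each is uniform in the intersection of $A_I$ with the query of $v$ at its position.

Put $\Delta_j=\xi_j\oplus y_j$. Given the injections and the addresses, $y$ is uniform. The bit $\Delta_j$ is $0$ if the relevant answer equals $\tau(x_j)$. Otherwise it is a fair coin, independent of $y$ and of the other coins. Thus $y$ is uniform and independent of $\Delta$. In particular, $v$ is selected through $J$ with overall probability $p(u,v)\Pr_y[J(y)=J]$. Summing over $J$ proves \eqref{eq:critical}.

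Now let $v$ fail, and condition on its being selected through $J$. This does not change the law of $\Delta$ just described. Put
\[
\Xi=\sum_{j\in J}\Delta_j-\sum_{j\notin J}\Delta_j .
\]
The word $y\oplus\one_J$ belongs to $C_s$, and its distance from $\xi=y\oplus\Delta$ is $\rho-\Xi$. So $\cE$ holds whenever $\Xi\ge q^3/4$. We have
\[
\E\,\Xi=\tfrac12\bigl(\rho\lie^+(I)-(K-\rho)\lie(I)\bigr)\ge\tfrac12\bigl(\rho/q-(K-2\rho)\bigr)=q^3/2 .
\]
The two sums in $\Xi$ are independent. Within each sum the positions are sampled without replacement, so the covariances are nonpositive. Hence $\Var\Xi\le K/4$, and Chebyshev's inequality gives $\Pr[\Xi<q^3/4]\le4K/q^6\le1/2$. Summing over $J$ proves \eqref{eq:leak}.

Every real $x$ satisfies $x^2/2\ge\one_\cE\cdot(ax-a^2/2)$. Apply this to $x=Z-\E Z$ in \eqref{eq:var}:
\[
z_\mu(u)\le\E\bigl[Z\,(1-a\one_\cE+a2^{-q})\bigr]+a^22^{-q}.
\]
The factor multiplying $Z$ is nonnegative, so we may replace $Z$ by $\sum_{v\text{ selected}}z(v)$. The coefficient of $z(v)$ becomes
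\[
(1-a+a2^{-q})\Pr[v\text{ is selected}]+a\Pr[v\text{ is selected and not }\cE].
\]
The lemma follows from \eqref{eq:critical} and \eqref{eq:leak}.
\end{proof}

It remains to handle the soundness error of the checking protocol. Fix a node just before it, and hence a table. Say that the prover \emph{wins} if it is accepted with lie rate below $2^{-7}$ in the last round. Call a node after $j$ rounds of the checking protocol \emph{hopeful} if some strategy wins from it with probability at least $H^{-2(r-j)}$. Call it \emph{lucky} if it is hopeful and its parent is not. By Lemma~\ref{lem:outer}(iii), the initial node is not hopeful. So every winning transcript passes through a lucky node.

\begin{lemma}\label{lem:plain}
A plain move $\mu$ at $u$ satisfies $z_\mu(u)\le\sum_vp(u,v)z(v)$. In a round of the checking protocol it also satisfies
\[
z_\mu(u)\le\sum_{v\text{ not lucky}}p(u,v)z(v)+H^{-2}.
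\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:var}. If $u$ is hopeful, it has no lucky child. Otherwise, the best winning probability from $u$ is the average over challenges of that of the best child. By Markov's inequality, at most an $H^{-2}$ fraction of the challenges have a hopeful child. For those challenges use $Z\le1$.
\end{proof}

\subsection{Step 5: Every Phase Loses a Constant Factor}

The \emph{charge} of a round is the sum of the additive terms in Lemmas~\ref{lem:agree}--\ref{lem:plain} over the moves available before it. For an internal node $u$, let $\gamma(u)$ be the charge of the next round. By \eqref{eq:strength}, the charges of the rounds of one phase sum to at most
\begin{equation}\label{eq:charge}
\frac{(T')^{2K_0+2}}h+\sum_s\frac h{2^s}\cdot\frac{16^s}{4h^2}\,2^{-q_s}+\frac{\ell^3}{H^2}\le\frac{3(T')^{2K_0+2}}h .
\end{equation}

\begin{lemma}\label{lem:phase}
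Let $u_0$ be a node at the start of a phase. Then
\[
z(u_0)\le2\sum_up(u_0,u)\gamma(u)+(1-\kappa)\sum_vp(u_0,v)z(v).
\]
Here $u$ ranges over the nodes of $S$ at or below $u_0$ whose next round belongs to the phase, and $v$ over the descendants of $u_0$ at the end of the phase.
\end{lemma}

\begin{proof}
\emph{Expanding the recursion.} Each of Lemmas~\ref{lem:agree}--\ref{lem:plain} multiplies $p(u,v)z(v)$ by a nonnegative \emph{factor}. For a plain move the factor is $0$ if $v$ is lucky and $1$ otherwise. Along any sequence of moves in the phase, the product of the factors is at most $e^\zeta\le2$, where
\[
\zeta=\sum_s\frac h{2^s}\cdot\frac{4^s}{2h}\,2^{-q_s}\le2^{-512}.
\]

The probabilities of the moves depend only on the round. So we can generate a random \emph{schedule} as follows. Independently choose a move for every round. Then go through the rounds in order, performing the chosen move unless the round is spanned by an earlier performed test.

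For an end node $v$, let $F(v)$ be the product of the factors of the performed moves, evaluated along the path to $v$. Substitute \eqref{eq:mix} and the three lemmas repeatedly until the end of the phase. No additive term is needed at a node outside $S$, where $z=0$. We obtain
\[
z(u_0)\le2\sum_up(u_0,u)\gamma(u)+\sum_vp(u_0,v)\,\E[F(v)]\,z(v).
\]
If the phase rejects at $v$, then $z(v)=0$. It remains to prove $\E F(v)\le1-\kappa$ when it accepts.

\emph{Every move has a fair chance.} If $I\ne[h]$, the comparison test for $I$ spans only rounds of intervals contained in the parent of $I$. So each round is spanned by at most two comparison tests of each scale. It is therefore skipped with probability at most $2\sum_s\pi_s\le1/2$, and this event depends only on earlier choices. Hence a move $\mu$ is performed with probability between $\pi_\mu/2$ and $\pi_\mu$. Two distinct moves $\mu,\mu'$ are both performed with probability at most $\pi_\mu\pi_{\mu'}$.

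\emph{Case 1: the prover wins at $v$.} The path contains a lucky node. With probability at least $1/2$ the plain move into that node is performed, and then $F(v)=0$. So $\E F(v)\le e^\zeta/2\le1-\kappa$.

\emph{Case 2: the last lie rate is at least $2^{-7}$.} For $s\le D$, let $\lambda_s$ be the average of $\lie(I)$ over the intervals of scale $s$. Let $\lambda_{D+1}$ be the lie rate of the last round. A query of a parent interval has one address in each half, so $\lambda_{s+1}$ is the average of $\lie^+(I)$ over the intervals of scale $s$.

It follows that $\lambda_{s+1}-\lambda_s$ is at most $1/q_s$ plus the total weight of the failed comparison tests of scale $s$. Also, $\lambda_0$ is at most the total weight of the failed agreement tests. Summing these inequalities gives
\[
\sum_{\mu\text{ failed}}\omega_\mu\ge2^{-7}-\sum_s1/q_s\ge2^{-8}.
\]
Choose $\theta\in(0,1]$ with $\theta\sum_{\mu\text{ failed}}\omega_\mu=2^{-8}$. Let $Y$ be the sum of $\theta a_\mu/2$ over the failed tests that are performed. Then $F(v)\le e^{\zeta-Y}$. By the definition of strength,
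\[
\sum_{\mu\text{ failed}}\pi_\mu\,\theta a_\mu/2=2^{-14}.
\]
Each summand of $Y$ is at most $1/4$. The bounds on performed moves now give $\E Y\ge2^{-15}$ and $\E Y^2\le2^{-16}+2^{-28}\le2^{-15}$. Therefore
\[
\E F(v)\le e^\zeta\bigl(1-\E Y+\tfrac12\E Y^2\bigr)\le e^\zeta(1-2^{-16})\le1-\kappa.\qedhere
\]
\end{proof}

\subsection{Assembling the Proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Define
\[
c(u)=\begin{cases}
4(1-\kappa)^{i-1}\gamma(u)\,p(u)&\text{if the round after $u$ belongs to phase $i$},\\
2(1-\kappa)^{i^\star}p(u)&\text{if $u$ is a leaf}.
\end{cases}
\]
Suppose that $\varphi$ is unsatisfiable. Apply Lemma~\ref{lem:phase} to the phases in turn. At the leaves, $z\le1$ on $S$ and $z=0$ elsewhere. This gives $z(\mathrm{root})\le c(S)/2$, which proves (b).

The ratio $c(u)/p(u)$ depends only on the depth of $u$. By \eqref{eq:charge}, every strategy therefore has cost at most
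\[
\sum_{i\ge1}12(1-\kappa)^{i-1}\frac{(T\nu_i)^{2K_0+2}\,\nu_i}H+\frac2H .
\]
Since $\nu_i<2i^2$, the series converges. So this is at most $C_T/H=\Gamma$ for an integer $C_T$ that depends only on $T$. Every path from the root lies in a strategy, which proves (c).

It remains to bound the sizes. As $K_s$ is polynomial in $s$, the challenges of the rounds $I$ in phase $i$ have at most
\[
\sum_s\frac{H}{\nu_i2^s}\cdot2K_s\bigl(s+\log(T\nu_i)\bigr)=O\Bigl(\frac{H\log(T\nu_i)}{\nu_i}\Bigr)
\]
bits. Their answers have $O(Hb/\nu_i)$ bits. Sum over the $O(\ell)$ phases and add Lemma~\ref{lem:outer}(i). A full transcript has $O(H)$ rounds, $O(H\log T)$ challenge bits and $O(Hb)=O(N/T)$ answer bits, with absolute constants.

Thus a strategy has $2^{O(H\log T)}$ nodes, and Lemma~\ref{lem:complete} gives (a). The whole tree has $2^{O(N\log T/T)}$ nodes. Constructing the codes, deciding acceptance and enumerating the sets $J$ each take time $2^{O(H)}N^{O(1)}$. Random functions can be sampled only at the inputs where they are needed. So we can construct $\cT$ and sample $X$ in the stated time.
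\end{proof}

\section{Lower Bounds}

\subsection{\cmc}

\begin{lemma}\label{lem:cmc}
In the setting of Theorem~\ref{thm:tree}, a randomized algorithm running in time $2^{O(N\log T/T)}$ constructs an instance of \cmc{} in which $\gcon$ is a tree and $k=3\cdot2^{C_0H\log T}$, such that:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item If $\varphi$ is satisfiable, it is a yes-instance.
\item Otherwise, with probability at least $0.99$, for all $\alpha\ge1$ every connected set of at most $\alpha k$ red vertices has at most $5\alpha\Gamma t$ neighbors.
\end{enumerate}
If $H>N/(2T)$, we may instead require that every red vertex has at most one blue neighbor, with $H\le\log k=O(H\log T)$.
\end{lemma}

\begin{proof}
Let $\Lambda=2^{C_0H\log T}$ and $k=3\Lambda$. To form $\gcon$, replace each node $u$ of $\cT$ by a path with $1+\lfloor\Lambda c(u)/\Gamma\rfloor$ vertices. Join its first vertex to the last vertex of the parent's path. The blue vertices are $t=(|\cT|+10)H^2$ independent samples of $X$. For each leaf, the last vertex of its path is adjacent in $\gcov$ to the samples that contain the leaf.

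The subtree of Theorem~\ref{thm:tree}(a) becomes a connected set of at most $2\Lambda$ vertices that covers all samples. This proves (i).

Suppose that $\varphi$ is unsatisfiable. Apply Hoeffding's inequality and a union bound over the at most $2^{|\cT|}$ rooted subtrees. With probability at least $0.99$, each rooted subtree $S$ meets at most $(c(S)+1/H)t$ samples.

Take a connected set $S'$ of at most $\alpha k$ vertices that covers something. Let $S$ be the smallest rooted subtree containing the leaves whose last vertex is in $S'$. Let $u$ be the node whose path contains the topmost vertex of $S'$. Every node of $S$, other than $u$ and its ancestors, has its whole path in $S'$. By Theorem~\ref{thm:tree}(c),
\[
c(S)\le\Gamma+\alpha k\Gamma/\Lambda\le4\alpha\Gamma .
\]
Since $1/H\le\Gamma$, this proves (ii).

For the last statement, replace $\Lambda$ by $\max\{\Lambda,t\}$, which is $2^{O(H\log T)}$ when $H>N/(2T)$. Then replace each edge $xy$ of $\gcov$, where $x$ is red, by a new red vertex adjacent only to $x$ in $\gcon$ and only to $y$ in $\gcov$. The solution in (i) needs $t\le\Lambda$ more vertices. A connected set that contains a new vertex either contains its red neighbor or is a singleton. So (ii) is preserved.
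\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fpt}]
Let $d,\delta$ be as in Poly-ETH, and suppose that the approximation algorithm exists. Given a system, replace it by $2N$ random linear combinations of its equations. Solutions are preserved, and an unsolvable system stays unsolvable with probability at least $1-2^{-N}$.

Choose $T$ so large that the reduction of Lemma~\ref{lem:cmc} and the polynomial factor in the algorithm's running time are both $O(2^{\delta N})$. For this $T$ we have $\log k=\Theta(H)$. So we can fix a constant power of two $H\ge H_T$ with $\alpha(k)/\beta(k)<H/(5C_T)$. Then $k$ and $f(k)$ are constants.

Run the algorithm on the instance of Lemma~\ref{lem:cmc}. Accept if it returns a connected set $S'$ with more than $5\max\{1,|S'|/k\}\,\Gamma t$ neighbors. If the system is solvable, a successful run returns such a set, because $\beta(k)>5\alpha(k)\Gamma$. If it is not, then with probability at least $0.98$ no such set exists. For large $N$ this decides solvability with bounded error in time $O(2^{\delta N})$, a contradiction.
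\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Start from a formula and choose $T$ as above. Let $H$ be the largest power of two that is at most $N/T$, and use the last statement of Lemma~\ref{lem:cmc}. Again $\log k=\Theta(H)$, so $\alpha(k)/\beta(k)<H/(5C_T)$ for large $N$. The same acceptance rule contradicts Formula-ETH.
\end{proof}

In \emph{submodular orienteering} we seek a walk of bounded length between given endpoints that maximizes a monotone submodular function of its vertices. Ratio $O(\log n)$ is achievable in polynomial time, even in directed graphs~\cite{BN}.

\begin{corollary}
Under Formula-ETH, submodular orienteering has no polynomial-time $o(\log n)$-approximation, even for coverage functions on undirected trees with unit lengths.
\end{corollary}

\begin{proof}
In the instances of Theorem~\ref{thm:poly}, ask for a closed walk of length at most $2k$ from the root. If $\varphi$ is satisfiable, a tour of the rooted solution covers everything. Otherwise Lemma~\ref{lem:cmc}(ii) applies to every such walk with $\alpha=2$. For fixed $T$ the gap is $\Omega(H)=\Omega(\log n)$.
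\end{proof}

\subsection{\gst}\label{sec:gst}

To gain the second logarithm, we add one layer above the tree. Its purpose is to make every solution of cost $H$ miss a random group with probability $e^{-O(H)}$.

\begin{proof}[Proof of Theorem~\ref{thm:gst}]
Let $\varphi$ be a formula, $T$ a constant power of two to be chosen, and $H$ the largest power of two that is at most $N/T$. Take $\cT,c,X$ from Theorem~\ref{thm:tree}. Also apply Proposition~\ref{prop:lc} to $\varphi$ with $\eta=1/(16H^4)$. This gives a graph with edge set $E$, in time $2^{O(\log^2N)}$. For each vertex $x$ of it, put $d_x=\deg(x)/|E|$.

\emph{Construction.} Create a new root. For each vertex $x$ and each label $\sigma$ of $x$, attach a copy $\cT_{x,\sigma}$ of $\cT$ to it. The edge from a node $u$ of this copy to its parent costs $d_xc(u)$. The edge to the new root costs an additional $d_x\Gamma$. Let $n$ be the number of vertices of the resulting tree.

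To draw a group, choose a uniform edge $e=xy$ with left end $x$, and a uniformly random function $f$ from right labels to $\{0,1\}$. Activate the copies $\cT_{x,\sigma}$ with $f(\psi_e(\sigma))=0$ and the copies $\cT_{y,\sigma'}$ with $f(\sigma')=1$. The group is the union of independent samples of $X$ in the active copies. Draw $g=4\cdot8^H(n+10)$ independent groups.

\emph{Completeness.} Suppose that $\varphi$ is satisfiable and take a labeling that satisfies all edges. For each $x$, buy the subtree of Theorem~\ref{thm:tree}(a) in the copy given by the label of $x$. The cost is at most $\sum_xd_x\cdot2\Gamma=4\Gamma$. Every group activates one of these copies and is met there.

\emph{Soundness.} Suppose that $\varphi$ is unsatisfiable and fix a rooted subtree $S$ of cost at most $H$. Let $L_x$ be the set of labels $\sigma$ for which $S$ enters $\cT_{x,\sigma}$, and put
\[
B_x=\sum_{\sigma\in L_x}\bigl(\Gamma+c(S\cap\cT_{x,\sigma})\bigr).
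\]
The average of $B_x+B_y$ over the edges $xy$ is the cost of $S$. So at least half of the edges satisfy $B_x+B_y\le2H$. Call these \emph{light}. Both lists of a light edge have size at most $2H/\Gamma\le2H^2$.

Label each vertex by a random member of its list, or arbitrarily if the list is empty. A light edge $e=xy$ with $\psi_e(L_x)\cap L_y\ne\emptyset$ is then satisfied with probability at least $1/(4H^4)$. Hence such edges form at most a $4H^4\eta=1/4$ fraction of $E$. At least a quarter of all edges are therefore light and have $\psi_e(L_x)\cap L_y=\emptyset$.

Fix such an edge. Partition the copies at $x$ and $y$ that $S$ enters according to the right label that controls their activation. Each class lies on one side of the edge. So the classes are activated independently, each as a whole and with probability $1/2$. Let $P_j$ be the probability that the group meets $S$ in class $j$, given that this class is active. Theorem~\ref{thm:tree}(b) gives $\sum_jP_j\le2H$. The group thus misses $S$ with probability
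\[
\prod_j(1-P_j/2)\ge e^{-\sum_jP_j}\ge e^{-2H}\ge8^{-H}.
\]
Overall, a random group misses $S$ with probability at least $8^{-H}/4$. So $S$ meets all $g$ groups with probability at most $e^{-n-10}$. By a union bound over subtrees, with probability at least $0.99$ there is no solution of cost at most $H$.

\emph{The gap.} The ratio between the two cases is at least $H/(4\Gamma)=H^2/(4C_T)$. Moreover,
\[
\log(n+g)=O(N\log T/T)=O(H\log T),
\]
with absolute constants for large $N$. Suppose that there is a polynomial-time algorithm with ratio $o(\log^2(n+g))$. Choose $T$ so that the reduction and the algorithm together take time $O(2^{\delta N})$, with $\delta$ as in Formula-ETH. For this fixed $T$ the ratio is $o(H^2)$. Reject if some group is empty. Otherwise accept exactly when the algorithm returns a solution of cost at most $H$. For large $N$ this decides $\varphi$ with bounded error, a contradiction.
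\end{proof}

\section{Conclusion}

Under the stated hypotheses, the best ratio for \cmc{} has order $\log k$ in both FPT and polynomial time. The best polynomial-time ratio for \gst{} has order $\log^2g$. Trees are already the hardest connectivity graphs. The $\log\log$ factor saved by quasi-polynomial algorithms cannot be saved in polynomial time.

\paragraph*{Future directions.}
\begin{itemize}[leftmargin=*,itemsep=0pt]
\item \textbf{Weaker hypotheses.} Does Theorem~\ref{thm:fpt} follow from the Parameterized Inapproximability Hypothesis, or Theorem~\ref{thm:gst} from $\mathsf{FPT}\ne\mathsf W[1]$?
\item \textbf{The leading constant.} The constant in our gap is very small and decreases polynomially with the exponent of the running time. Is the best ratio for \gst{} in time $n^{a}$ of order $\log^2n/\log a$?
\item \textbf{Derandomization.} We sample the elements and the groups. An explicit choice would allow deterministic hypotheses.
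\end{itemize}

\end{document}
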